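\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}

\title{Rosy and NSOP division rings are centrally finite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hempel and Palac\'in proved that a superrosy division ring has finite dimension over its centre. We prove this, in every characteristic, for all rosy division rings and for all division rings without the strict order property. In particular it holds for stable and for simple division rings of characteristic zero. We also show that a division ring of positive characteristic and of infinite dimension over its centre is undecidable, is not $n$-dependent for any $n$, and does not eliminate $\exists^\infty$. Both results follow from a dichotomy that assumes no model-theoretic tameness.
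\end{abstract}

\maketitle

\section{Introduction}

A division ring is \emph{centrally finite} if it has finite dimension over its centre, and \emph{centrally infinite} otherwise. The words stable, simple and rosy refer to the first-order theory, and NSOP means ``without the strict order property''.

\subsection*{Previous results}
Superstable division rings are commutative by work of Cherlin and Shelah \cite{Ch,CS}, and so are supersimple ones by Pillay, Scanlon and Wagner \cite{PSW}. Hempel and Palac\'in \cite{HP} proved that superrosy division rings, and division rings of finite burden, are centrally finite. All these results depend on a global rank.

Without such a rank, central finiteness has been proved in \emph{positive characteristic}:
\begin{itemize}
\item for stable and simple division rings, by Milliet \cite{M1};
\item for rosy division rings, by Hempel and Palac\'in \cite{HP};
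\item for NIP and NTP$_2$ division rings, by Milliet \cite{M2}.
\end{itemize}
Recently Conant, Freitag, Terry and Ye \cite{CFTY} proved that infinite stable fields of positive characteristic are separably closed. With \cite{M1}, it follows that stable division rings of positive characteristic are commutative. To our knowledge, central finiteness was open in characteristic zero even for stable division rings, and it was open for NSOP division rings in every characteristic.

\subsection*{New results}
Rings are associative and unital, and subrings contain $1$. A \emph{domain} is a nonzero ring without zero divisors, not necessarily commutative. Fields are commutative. Definable means definable with parameters.

\begin{mainthm}\label{A}
Every domain interpretable in a rosy structure or in an NSOP structure is a centrally finite division ring. In particular, every stable or simple division ring, of any characteristic, is centrally finite.
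\end{mainthm}

The conclusion cannot be strengthened to commutativity, because Hamilton's quaternions are superrosy.

Say that a division ring $D$ \emph{codes finite sets} if there are an infinite definable subfield $k\subseteq D$ and a single ring formula $\varphi(x,\bar y)$ such that every finite subset of $k$ equals $\varphi(D,\bar b)$ for some tuple $\bar b$ from $D$. Write $\delta_a(y)=ay-ya$. Theorem~\ref{A} follows from the next dichotomy.

\begin{mainthm}\label{B}
Let $D$ be an $\aleph_0$-saturated, centrally infinite division ring. Then $D$ codes finite sets, or else all of the following hold:
\begin{enumerate}
\item $D$ has characteristic zero;
\item $\delta_a\colon D\to D$ is surjective for every $a$ transcendental over the centre;
\item some definable commutative subring of $D$ is not a field.
\end{enumerate}
\end{mainthm}

The dichotomy also strengthens Milliet's theorem on NTP$_2$ division rings.

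\begin{mainthm}\label{C}
Let $D$ be a centrally infinite division ring. Suppose that $D$ has positive characteristic, or that $xy-yx=1$ has no solution in $D$. Then the theory of $D$ is undecidable, has TP$_2$, has the $n$-independence property for every $n\geq1$, and does not eliminate $\exists^\infty$.
\end{mainthm}

The assertion about TP$_2$ in positive characteristic is the result of \cite{M2}. The other assertions appear to be new. We do not decide whether NIP division rings of characteristic zero are centrally finite, nor whether stable ones are commutative.

\subsection*{Method}
The main new tool is Lemma~\ref{coding}, which uses division with remainder to define the set of roots of a split polynomial by a formula independent of the degree. We apply it twice. In a division ring that does not code finite sets, the first application makes inner derivations surjective. The second solves the differential equation $\partial v=v$, provided that definable commutative subrings are fields. In characteristic zero these two steps make every transcendental element $a$ conjugate to $a+1$, hence to $-a^{-1}$, and this produces an infinite chain of centralizers.

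Several ingredients come from earlier work. Milliet \cite{M2}, adapting an argument of Scanlon, proved the surjectivity statement for stable division rings by a different method. The use of $\delta_a^{p^n}=\delta_{a^{p^n}}$ follows \cite{M1,HP}. The differential field and the logarithmic derivative in Section~\ref{zero} appear in \cite{HP}, where they are controlled by ranks. Lemma~\ref{indep} is a variant of Amitsur's lemma on locally linearly dependent operators \cite{Am}.

\section{Preliminaries}

Throughout, $D$ is a division ring with centre $F$. The centre of a ring $E$ is $Z(E)$, and $C_D(a)$ is the centralizer of $a$. ``Transcendental'' means transcendental over $F$ unless another field is named. The map $\delta_a$ is a derivation with kernel $C_D(a)$, and it is right $C_D(a)$-linear.

We use three classical facts.

\begin{fact}[Brauer; see {\cite[\S15]{Lam}}]\label{brauer}
If $a\in D$ is algebraic of degree $d$ over $F$, then $D$ has left and right dimension $d$ over $C_D(a)$. If $a$ is transcendental, both dimensions are infinite.
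\end{fact}

\begin{fact}[Jacobson \cite{Ja}]\label{jac}
A division ring that is algebraic of bounded degree over its centre is centrally finite. Consequently, an $\aleph_0$-saturated centrally infinite division ring contains a transcendental element.
\end{fact}

\begin{fact}[Density theorem; see {\cite[\S11]{Lam}}]\label{dens}
Let $V$ be a simple module over a ring $A$. If $u_1,\dots,u_m\in V$ are linearly independent over $\operatorname{End}_A(V)$ and $e_1,\dots,e_m\in V$, then some element of $A$ sends each $u_i$ to $e_i$.
\end{fact}

Let $E$ be a definable division subring of $D$. If $D$ is $\aleph_0$-saturated, so is $E$. If $E$ codes finite sets, so does $D$.

\section{The coding lemma}\label{seccoding}

Let $k$ be an infinite definable subfield of $D$, and regard $D$ as a right $k$-vector space. Let $\Lambda\subseteq D$ be a definable $k$-subspace. Fix $b\in D$ and let $T$ be the $k$-linear map $y\mapsto by$. Thus $(T-c)y=by-yc$ for $c\in k$. For $n\geq1$ and $g\in D$, put
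\[
\Lambda_n=\{y\in D: y,by,\dots,b^{n-1}y\in\Lambda\},\qquad
S(g)=\{c\in k: g\in(T-c)\Lambda\}.
\]
Both $\Lambda_n$ and $(T-c)\Lambda$ are $k$-subspaces of $D$.

\begin{lemma}\label{coding}
Let $X\subseteq k$ have $n\geq1$ elements. Suppose that $\Lambda_n\not\subseteq(T-c)\Lambda$ for every $c\in X$. Then $X=S(h)\setminus S(g)$ for some $g,h\in D$.
\end{lemma}

\begin{proof}
A vector space over an infinite field is not a finite union of proper subspaces. So there is $g\in\Lambda_n$ with $S(g)\cap X=\emptyset$. Put
\[
P(t)=\prod_{c\in X}(t-c)\in k[t],\qquad h=P(T)g.
\]
For any $c\in k$, write $P(t)=(t-c)Q(t)+P(c)$ with $\deg Q=n-1$. Since $g\in\Lambda_n$, we have $Q(T)g\in\Lambda$. Therefore
\[
h\equiv gP(c)\pmod{(T-c)\Lambda}.
\]
Hence $c\in S(h)$ if and only if $P(c)=0$ or $c\in S(g)$. Thus $S(h)$ is the disjoint union of $X$ and $S(g)$.
\end{proof}

The set $S(h)\setminus S(g)$ is defined by an instance of a formula that depends only on the formulas defining $k$ and $\Lambda$. That formula does not depend on $n$ or on the values of the parameters. The empty set is obtained by taking $g=h$.

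\section{Inner derivations that are not surjective}

\begin{lemma}\label{indep}
Let $C$ be a division subring with $F\subseteq C\subseteq D$, such that $D$ has infinite left dimension over $C$. Let $b_1,\dots,b_n\in D$ be linearly independent over $F$. For every finite-dimensional left $C$-subspace $W$ of $D$, there is $u\in D$ such that $ub_1,\dots,ub_n$ are left $C$-linearly independent modulo $W$.
\end{lemma}

\begin{proof}
Call an additive map $D\to D$ \emph{small} if its image lies in a finite-dimensional left $C$-subspace. A tensor $\sum c_i\otimes d_i\in C\otimes_F D$ induces the map $y\mapsto\sum c_iyd_i$.

We first show that no nonzero tensor induces a small map. Otherwise take such a tensor $\sum_{i=1}^m c_i\otimes d_i$ with $m$ minimal, and let $\theta$ be its map. The $c_i$ are then $F$-independent. Multiplying on the right by $d_1^{-1}$, we may assume $d_1=1$. For $d\in D$, the map $y\mapsto\theta(yd)-\theta(y)d$ is small and is induced by $\sum_{i\geq2}c_i\otimes(dd_i-d_id)$. By minimality this tensor is zero for every $d$, so all $d_i$ lie in $F$. Then $\theta$ is left multiplication by the nonzero element $\sum c_id_i$. It is surjective, hence not small, a contradiction.

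We now prove the lemma by induction on $n$, the case $n=0$ being trivial. Say that $v\in D$ is \emph{free over} a left $C$-subspace $U$ if $vb_1,\dots,vb_{n-1}$ are independent modulo $U$. By induction there is a free element over every finite-dimensional $U$. Suppose that the conclusion fails for $W$. Then
\begin{equation}\label{dep}
vb_n\in W+\sum_{i<n}Cvb_i\quad\text{whenever $v$ is free over $W$.}
\end{equation}
Fix $u$ free over $W$. By \eqref{dep} there are $c_i\in C$ such that the map
\[
\theta(y)=yb_n-\sum_{i<n}c_iyb_i
\]
satisfies $\theta(u)\in W$. Put $W'=W+\sum_{i<n}Cub_i$.

Let $v$ be free over $W'$. The $2(n-1)$ elements $ub_i,vb_i$ with $i<n$ are independent modulo $W$. In particular $v$ and $u+v$ are free over $W$. By \eqref{dep} there are $e_i,f_i\in C$ with
\[
\sum_{i<n}e_ivb_i\equiv\theta(v)\equiv\theta(u+v)\equiv\sum_{i<n}f_i(u+v)b_i\pmod W.
\]
Comparing coefficients gives $f_i=e_i=0$. So $\theta(v)\in W$.

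Given any $y\in D$, choose $v$ free over $W'+\sum_{i<n}Cyb_i$. Both $v$ and $v+y$ are free over $W'$, so $\theta(y)=\theta(v+y)-\theta(v)\in W$. Thus $\theta$ is small. But it is induced by $1\otimes b_n-\sum_{i<n}c_i\otimes b_i$, which is nonzero because the $b_i$ are $F$-independent. This is a contradiction.
\end{proof}

\begin{lemma}\label{crt}
Let $a\in D$, $C=C_D(a)$ and $H=\delta_a(D)$. If $u_1,\dots,u_m\in D$ are left $C$-linearly independent and $e_1,\dots,e_m\in D$, then there is $y\in D$ with $u_iy\equiv e_i\pmod H$ for all $i$.
\end{lemma}

\begin{proof}
The maps $u\mapsto\sum_j a^jud_j$, where the sum is finite, $j\geq0$ and $d_j\in D$, form a ring $A$ of additive endomorphisms of $D$. It contains all right multiplications, so $D$ is a simple $A$-module. The $A$-endomorphisms of $D$ are exactly the left multiplications by elements of $C$. By Fact~\ref{dens} there are $d_j\in D$ with $\sum_j a^ju_id_j=e_i$ for all $i$.

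For every $v\in D$ we have $av\equiv va\pmod H$, and hence $a^jv\equiv va^j\pmod H$. So $y=\sum_j d_ja^j$ is as required.
\end{proof}

\begin{prop}\label{nonsurj}
Let $a\in D$ be transcendental with $\delta_a(D)\neq D$, and put $C=C_D(a)$. Suppose that $k\subseteq Z(C)$ is an infinite definable subfield such that $C_D(c)=C$ for every transcendental $c\in k$. Then $D$ codes finite sets.
\end{prop}

If $F$ is infinite, then $k=F$ always satisfies the hypothesis on $k$.

\begin{proof}
The set $H=\delta_a(D)$ is a proper right $C$-subspace of $D$. So $M=(D/H)^2$ is a right $C$-space of dimension at least $2$.

Let $X\subseteq k$ have $n\geq1$ elements. By Fact~\ref{brauer} and Lemma~\ref{indep}, there is $u\in D$ such that $u,ua,\dots,ua^{2n+1}$ are left $C$-independent. Define a right $C$-linear map
\[
\pi\colon D\to M,\qquad \pi(y)=(uy+H,\ uay+H).
\]
We use the notation of Section~\ref{seccoding} with $\Lambda=\ker\pi$ and $b=a^2$. By Lemma~\ref{crt}, the map
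\begin{equation}\label{onto}
D\to M^{n+1},\qquad y\mapsto\bigl(\pi(y),\pi(by),\dots,\pi(b^ny)\bigr)
\end{equation}
is surjective.

Fix $c\in X$ and let $N=\ker(T-c)=\{y: by=yc\}$. If $N$ contains some $w\neq0$, then $c=w^{-1}bw$ is transcendental and $N=wC_D(c)=wC$. In all cases, therefore, $\pi(N)$ is a right $C$-subspace of dimension at most $1$. Choose $\mu\in M\setminus\pi(N)$. By the surjectivity of \eqref{onto}, there is $y\in D$ with
\[
\pi(b^iy)=\mu c^i\qquad(0\leq i\leq n).
\]
Put $g=by-yc$. For $i<n$ we have $\pi(b^ig)=\mu c^{i+1}-\mu c^ic=0$, so $g\in\Lambda_n$. If $g=(T-c)y'$ with $y'\in\Lambda$, then $y-y'\in N$ and $\mu=\pi(y-y')\in\pi(N)$, contrary to the choice of $\mu$. Hence $\Lambda_n\not\subseteq(T-c)\Lambda$.

By Lemma~\ref{coding}, $X$ has the form $S(h)\setminus S(g')$. In the definition of $\Lambda$, only the parameter $u$ depends on $X$. So one formula serves for all $X$.
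\end{proof}

\begin{prop}\label{tower}
Let $D$ be $\aleph_0$-saturated and let $a\in D$ be transcendental. Suppose that $a_0=a,a_1,a_2,\dots$ are elements of $F(a)\setminus F$ with
\[
C_D(a_0)\subsetneq C_D(a_1)\subsetneq C_D(a_2)\subsetneq\cdots.
\]
Then $D$ codes finite sets.
\end{prop}

\begin{proof}
Put $E_n=C_D(a_n)$ and $C=E_0$. The centre of $E_n$ contains the infinite field $F(a_n)$. As $a_n$ is a nonconstant rational function of $a$, the element $a$ is algebraic over $F(a_n)$. Let $d_n$ be its degree over $Z(E_n)$.

The centralizer of $a$ in $E_n$ is $C$. By Fact~\ref{brauer}, $E_n$ has right dimension $d_n$ over $C$, so the $d_n$ increase strictly. Moreover, $\delta_a$ restricts to a right $C$-linear endomorphism of the finite-dimensional space $E_n$ with nonzero kernel. Hence $\delta_a(E_n)\neq E_n$.

The following conditions on an element $e$ form a partial type over $a$:
\begin{itemize}
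\item $ea=ae$ and $\delta_a(C_D(e))\neq C_D(e)$;
\item for each $m$, the field $Z(C_D(e))$ has at least $m$ elements, and $1,a,\dots,a^m$ are linearly independent over it.
\end{itemize}
Every finite part is satisfied by $a_n$ for large $n$. Let $e\in D$ realize the type, and put $E=C_D(e)$. Then $Z(E)$ is infinite, $a\in E$ is transcendental over $Z(E)$, and $\delta_a(E)\neq E$. By Proposition~\ref{nonsurj}, $E$ codes finite sets, and therefore so does $D$.
\end{proof}

\section{Positive characteristic}

\begin{prop}\label{charp}
An $\aleph_0$-saturated centrally infinite division ring $D$ of characteristic $p>0$ codes finite sets.
\end{prop}

\begin{proof}
Left and right multiplication by an element $a$ commute, so $\delta_a^{p^n}=\delta_{a^{p^n}}$ for all $n$. Transcendental elements exist by Fact~\ref{jac}.

\emph{Case 1: $F$ is infinite.} Let $a$ be transcendental. If $\delta_a$ is not surjective, apply Proposition~\ref{nonsurj}. Otherwise, for each $m$ there is $y$ with $\delta_a^m(y)=1$, and so $\ker\delta_a^m\subsetneq\ker\delta_a^{m+1}$. The centralizers $C_D(a^{p^n})=\ker\delta_a^{p^n}$ then increase strictly, and Proposition~\ref{tower} applies.

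\emph{Case 2: $F$ is finite.} For transcendental $c$, the definable division ring $C_D(c)$ has infinite centre. If one of these rings is centrally infinite, it codes finite sets by Case~1 and we are done. So assume that
\[
m(c)=[C_D(c):Z(C_D(c))]
\]
is finite for every transcendental $c$. By saturation these numbers are bounded. Choose a transcendental $a$ with $m(a)$ maximal. Put $C=C_D(a)$ and $k=Z(C)$. The field $k$ is infinite, since it contains $a$.

Let $c\in k$ be transcendental and put $E=C_D(c)$, so that $C\subseteq E$. The elements of $Z(E)$ commute with $a$, so they lie in $C$, and hence in $k$. Therefore
\[
m(a)=[C:k]\leq[C:Z(E)]\leq[E:Z(E)]=m(c)\leq m(a),
\]
and $E=C$. Thus $k$ satisfies the hypothesis of Proposition~\ref{nonsurj}.

In particular $C_D(a^p)=C$. If $\delta_a(y)=1$, then $\delta_{a^p}(y)=\delta_a^p(y)=0$. This gives $y\in C$ and $\delta_a(y)=0$, a contradiction. So $\delta_a$ is not surjective, and Proposition~\ref{nonsurj} applies.
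\end{proof}

\section{Characteristic zero}\label{zero}

\begin{prop}\label{exp}
Let $D$ have characteristic zero. Suppose that $D$ does not code finite sets and that every definable commutative subring of $D$ is a field. If $a,x\in D$ satisfy $ax-xa=1$, then $a$ is conjugate to $a+1$.
\end{prop}

\begin{proof}
Write $\partial=\delta_a$, so that $\partial x=1$. If $vx=xv$, then applying $\partial$ gives $(\partial v)x=x(\partial v)$. So $\partial$ preserves $C_D(x)$. A derivation of a ring preserves its centre. Hence $\partial$ restricts to a derivation of the definable field $K=Z(C_D(x))$, which contains $x$.

The map $v\mapsto v^{-1}\partial v$ is a homomorphism from $K^\times$ to $(K,+)$. Its image $\Lambda$ is a definable additive subgroup of $K$. Since
\[
v^{-1}av=a+v^{-1}\partial v,
\]
it suffices to prove that $1\in\Lambda$.

The set
\[
k=\{c\in K:\partial c=0\text{ and }c\Lambda\subseteq\Lambda\}
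\]
is a definable commutative subring. By hypothesis it is a field, so it contains $\mathbb Q$, and $\Lambda$ is a $k$-vector space. For $c\in k$ we have $\partial(x-c)=1$. Hence $x-c\neq0$ and
\begin{equation}\label{poles}
(x-c)^{-1}\in\Lambda\qquad(c\in k).
\end{equation}

Use the notation of Section~\ref{seccoding} with this $k$ and $\Lambda$, and with $b=x$. On $K$, the operator $T-c$ is multiplication by $x-c$. As $D$ does not code finite sets, Lemma~\ref{coding} shows that there are $n\geq1$ and $c\in k$ with
\[
\Lambda_n\subseteq(x-c)\Lambda.
\]
Let $g\in\Lambda_n$ and put $g'=(x-c)^{-1}g$, so that $g'\in\Lambda$. The identity
\[
x^{i+1}g'=cx^ig'+x^ig
\]
shows by induction that $x^ig'\in\Lambda$ for all $i\leq n$. In particular $g'\in\Lambda_n$. Thus $(x-c)^{-1}$ belongs to
\[
R=\{r\in K:r\Lambda_n\subseteq\Lambda_n\}.
\]
This is a definable commutative subring containing $k$. By hypothesis it is a field, so $x-c\in R$. Hence $k[x]\subseteq R$.

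Now put $q=x(x-1)\cdots(x-n+1)\in R$. For $i<n$, partial fractions express $x^i/q$ as a $\mathbb Q$-linear combination of the elements $(x-j)^{-1}$ with $0\leq j<n$. By \eqref{poles}, $q^{-1}\in\Lambda_n$. Therefore $1=qq^{-1}\in\Lambda_n\subseteq\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Assume that $D$ does not code finite sets. Proposition~\ref{charp} gives (1). Then $F$ is infinite, and Proposition~\ref{nonsurj} gives (2).

Suppose that (3) fails, and write $\sim$ for conjugacy in $D$. By (2) and Proposition~\ref{exp}, we have $y\sim y+1$ for every transcendental $y$. Applied to $-y^{-1}$, this gives $-y^{-1}\sim1-y^{-1}$. The map $z\mapsto-z^{-1}$ preserves conjugacy, so also $y\sim y(1-y)^{-1}$. Hence every transcendental $a$ satisfies
\[
a\ \sim\ a+1\ \sim\ (a+1)(-a)^{-1}=-1-a^{-1}\ \sim\ -a^{-1}.
\]
Choose $w$ with $w^{-1}aw=-a^{-1}$. Then $w$ commutes with $a-a^{-1}$. It does not commute with $a$, because $a^2\neq-1$. Thus
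\[
C_D(a)\subsetneq C_D(a-a^{-1})
\]
for every transcendental $a$, and $a-a^{-1}$ is again transcendental.

By Fact~\ref{jac} there is a transcendental element $a_0$. Put $a_{n+1}=a_n-a_n^{-1}$. Proposition~\ref{tower} now shows that $D$ codes finite sets, a contradiction.
\end{proof}

\section{Model-theoretic consequences}

A group satisfies the \emph{uniform chain condition} if, for each formula, there is a finite bound on the lengths of strict chains of subgroups defined by instances of that formula. In an NSOP theory every interpretable group satisfies this condition, since no formula has arbitrarily long strict chains of instances. Groups definable in a rosy theory satisfy it by a result of Ealy, Krupi\'nski and Pillay \cite[section ``Rosy groups'']{EKP}. This includes interpretable groups, as rosiness is unchanged by adding imaginary sorts. We use no other property of rosy or NSOP theories.

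\begin{proof}[Proof of Theorem~\ref{A}]
Being a division ring of a given finite dimension over its centre is a first-order property. So we may assume that the ambient structure is sufficiently saturated.

Let $R$ be any interpretable domain and let $0\neq r\in R$. The additive subgroups $r^nR$ form a uniformly definable descending chain. So $r^n\in r^{n+1}R$ for some $n$, and $r$ has a right inverse. Hence $R$ is a division ring.

Thus the given domain is a division ring $D$, and all its definable commutative subrings are fields. Suppose that $D$ is centrally infinite. By Theorem~\ref{B}, some formula $\varphi(x,\bar y)$ codes the finite subsets of an infinite subfield $k$.

For a tuple $\bar b$, let $B_{\bar b}$ be the collection of all sets $\varphi(D,\bar c)$ contained in $\varphi(D,\bar b)$. These collections are uniformly interpretable, by identifying tuples $\bar c$ that define the same set. If $\varphi(D,\bar b)$ is a finite subset of $k$, then $B_{\bar b}$ is its full power set. By saturation there is $\bar b$ such that $B_{\bar b}$ is an infinite Boolean algebra of subsets of $\varphi(D,\bar b)$.

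This algebra is an interpretable group under symmetric difference. Its principal ideals are uniformly definable subgroups, and they include arbitrarily long strict chains. This contradicts the uniform chain condition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
The hypotheses pass to elementary extensions, so we may assume that $D$ is $\aleph_0$-saturated. By Fact~\ref{jac} there is a transcendental element, so (1) or (2) of Theorem~\ref{B} fails. Hence some formula $\varphi(x,\bar y)$ codes the finite subsets of an infinite subfield $k$. Its instances define arbitrarily large finite sets, so $\exists^\infty$ is not eliminated.

\emph{TP$_2$.} Given $m$, identify a finite subset of $k$ with the set of all functions $f\colon\{1,\dots,m\}\to\{1,\dots,m\}$. Each set $X_{ij}=\{f:f(i)=j\}$ is defined by an instance of $\varphi$. For fixed $i$ these sets are pairwise disjoint, while $\bigcap_i X_{i,f(i)}\neq\emptyset$ for every $f$. By compactness, $\varphi$ has TP$_2$.

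For the remaining assertions, note that if $X,Y\subseteq k$ are finite, then $(s,t)\mapsto s+\lambda t$ is injective on $X\times Y$ for all but finitely many $\lambda\in k$.

\emph{The $n$-independence property.} By this observation and induction, for each $m$ there are sets $A_1,\dots,A_n\subseteq k$ of size $m$ such that addition is injective on $A_1\times\dots\times A_n$. Every subset of this product is then cut out by an instance of $\varphi(x_1+\dots+x_n,\bar y)$. By compactness, this formula has the $n$-independence property.

\emph{Undecidability.} For parameters $\bar b,\bar c,\lambda$ from $D$ with $\varphi(D,\bar b)\neq\emptyset$, consider the structure with universe $\varphi(D,\bar b)$ and with the binary relation $\varphi(s+\lambda t,\bar c)$ in the variables $s,t$. By the observation above, every nonempty finite structure with one binary relation is isomorphic to one of these.

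Let $\Sigma$ be the set of sentences true in all these structures. If the theory of $D$ were decidable, then $\Sigma$ would be recursive, by quantifying over the parameters. But $\Sigma$ contains every valid sentence, and it contains no sentence that fails in a finite structure. By Trakhtenbrot's inseparability theorem for one binary relation \cite{Tr,BGG}, no recursive set has these two properties.
\end{proof}

Finally, Theorem~\ref{A} reduces the classification of the division rings considered here to questions about fields and their Brauer groups.

\begin{cor}
In the language of rings, a division ring is stable, simple, rosy or NSOP if and only if it is centrally finite and its centre has the same property. Moreover:
\begin{enumerate}
\item if every infinite stable field is separably closed, then every stable division ring is commutative;
\item if every infinite simple field is pseudo-algebraically closed, then every simple division ring is commutative.
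\end{enumerate}
\end{cor}

\begin{proof}
The centre is definable in the division ring. A centrally finite division ring is definable in its centre, with structure constants as parameters. So the first assertion follows from Theorem~\ref{A}. The other two follow because finite, separably closed and pseudo-algebraically closed fields have trivial Brauer group.
\end{proof}

Milliet \cite{M2} observed the implications (1) and (2) in positive characteristic.

\end{document}
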